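\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf R}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathbf C}
\newcommand{\G}{\mathbf G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\fu}{\mathfrak u}
\newcommand{\Cb}{\overline{C}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[The Lefschetz cone and a theorem of Tits type]
{Convexity of the Lefschetz cone and a sharp theorem of Tits type}
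\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact K\"ahler manifold of dimension $n$. We first show that
the real $(1,1)$-classes which can be joined to a K\"ahler class through
classes with the hard Lefschetz property form a convex cone. This makes the
Lie-Kolchin theorem of Keum, Oguiso and Zhang available for all Hodge
automorphisms of the cohomology ring, geometric or not. We deduce that, for any
group of automorphisms of $X$, the real rank of its Zariski closure in
cohomology \emph{plus} the nilpotency class of the unipotent radical is at most
$n-1$. More generally, we determine the exact range of these invariants for
semigroups of surjective endomorphisms.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact K\"ahler manifold of dimension $n\ge 1$. For a subgroup
$G$ of $\Aut(X)$, put
$$G^*=\{g^*\mid g\in G\}\subset \GL(H^*(X,\Q)).$$
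By Tits' Theorem [Ti], either $G^*$ contains $\Z*\Z$ or it is virtually
solvable. To study the second case, Keum, Oguiso and Zhang proved the following
result. A closed convex cone is called \emph{strictly convex} if it contains no
line.

\begin{theorem}[{[KOZ]}]\label{LK}
Let $C\neq\{0\}$ be a strictly convex closed cone in a finite dimensional real
vector space. A solvable linear group which preserves $C$ and has connected
Zariski closure has a common eigenvector in $C$.
\end{theorem}

Their Conjecture of Tits type says that a group $G$ not containing $\Z*\Z$ has
a finite-index subgroup $G_1$ whose elements of null entropy form a normal
subgroup $N(G_1)$, with $G_1/N(G_1)$ free abelian of rank at most $n-1$. The
abelian case is due to Dinh and Sibony [DS]. The conjecture was verified in
[KOZ] for surfaces, tori, hyperk\"ahler manifolds and minimal threefolds, and
was then proved by Zhang [Zh].

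Later work treats $N(G_1)$ at the two ends of the range of ranks. If the rank
is $n-1$, then $N(G_1)^*$ is finite, by Dinh, Hu and Zhang [DHZ]. For groups of
null entropy, Dinh, Lin, Oguiso and Zhang [DLOZ] showed that $G^*$ is virtually
of derived length at most $n-1$, and they conjectured the same bound for the
nilpotency class [DLOZ, Conjecture 1.5]. Among groups containing $\Z*\Z$,
lattices of higher rank were treated by Cantat and Zeghib [CZ].

We shall prove one inequality which links the rank to the nilpotency class. It
needs no solvability, and the group need not act on $X$ at all. Let $\cA(X)$ be
the real algebraic group of all automorphisms of the graded algebra $H^*(X,\R)$
which preserve the Hodge decomposition. It contains $f^*$ for every surjective
endomorphism $f$ of $X$, and hence the Zariski closure of any semigroup of such
maps. The difficulty, pointed out by Lo Bianco [LB] in his study of threefolds,
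is that a Zariski closure need not preserve the K\"ahler cone. Our first result
supplies a cone which it does preserve.

\begin{theorem}[Convexity of the Lefschetz cone]\label{convexint}
Consider the set of classes in $H^{1,1}(X,\R)$ satisfying the hard Lefschetz
theorem, and let $\cL(X)$ be its connected component containing the K\"ahler
cone. Then $\cL(X)$ is a convex cone, and its closure is strictly convex.
\end{theorem}

The identity component of the Lie group $\cA(X)$ obviously preserves $\cL(X)$.
So Theorem \ref{LK} applies to each of its connected solvable subgroups. This
leads to our main result. Recall that the \emph{real rank} of a real algebraic
group is the dimension of a maximal $\R$-split torus. The trivial group has
nilpotency class $0$.

\begin{theorem}[Theorem of Tits type for the cohomology ring]\label{main}
Let $\G\subset\GL(H^*(X,\Q))$ be a connected algebraic group over $\Q$ with
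$\G(\R)\subset\cA(X)$. Let $r$ be its real rank, $s$ the rank of its group of
characters defined over $\Q$, and $c$ the nilpotency class of its unipotent
radical. Then
$$s\le r\le n\qquad\text{and}\qquad r-s+c\le n-1 .$$
Conversely, every triple of non-negative integers satisfying these inequalities
occurs for the identity component of the Zariski closure of a semigroup of
surjective endomorphisms of an abelian $n$-fold. If $s=0$, it occurs for a
solvable group of automorphisms.
\end{theorem}

\begin{corollary}\label{tits}
Let $G$ be any subgroup of $\Aut(X)$. Then the identity component of the
Zariski closure of $G^*$ satisfies $r+c\le n-1$. Moreover, one of the following
holds:
\begin{itemize}
\item[(1)] $G$ contains $\Z*\Z$.
\item[(2)] $G$ has a finite-index subgroup $G_1$ such that $N(G_1)$ is a normal
subgroup, $G_1/N(G_1)$ is free abelian, $N(G_1)^*$ is nilpotent, and
$$\rank\, G_1/N(G_1)\;+\;\text{\rm (nilpotency class of $N(G_1)^*$)}\;\le\; n-1 .$$
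\end{itemize}
Every pair of values allowed by this inequality occurs.
\end{corollary}

Zhang's estimate, the finiteness result of [DHZ] and the conjecture of [DLOZ]
are the extreme cases of (2). The method also gives information on a single
map, invertible or not. For automorphisms of threefolds, more precise results
of the following kind are in [LB].

\begin{theorem}\label{endo}
Let $f$ be a surjective endomorphism of $X$, with dynamical degrees
$d_1,\dots,d_n$.
\begin{itemize}
\item[(1)] For every eigenvalue $\lambda$ of $f^*$ on $H^*(X,\C)$, the number
$\log|\lambda|$ is a $\Q$-linear combination of $\log d_1,\dots,\log d_n$.
\item[(2)] The Jordan blocks of $f^*$ on $H^2(X,\C)$ have size at most $2n-1$.
\end{itemize}
\end{theorem}

Theorem \ref{convexint} is proved in Section 2. In Section 3 we combine it with
two results on degenerations of Hodge structures. Section 4 treats split tori
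and Section 5 unipotent groups. The proofs are completed in Section 6.

\section{Convexity of the Lefschetz cone}

{\bf (2.1)} Our inductions leave the class of cohomology rings, so we work
abstractly. A \emph{Hodge algebra of dimension $n$} is a finite dimensional
graded-commutative real algebra $H=\bigoplus_{k=0}^{2n}H^k$ with $H^0=\R$,
together with:
\begin{itemize}
\item Hodge decompositions $H^k_\C=\bigoplus_{p+q=k}H^{p,q}$ ($0\le p,q\le n$)
compatible with the product;
\item an isomorphism $\int:H^{2n}\to\R$ for which $(u,v)\mapsto\int uv$ is a
perfect pairing.
\end{itemize}
We write $\Aut(H)$ for the real algebraic group of algebra automorphisms
preserving every $H^{p,q}$. Put $V=H^2\cap H^{1,1}$, and let $L_\alpha$ denote
multiplication by $\alpha$.

A class $\omega\in V$ is \emph{Lefschetz} if it is not a zero of the polynomial
$$D(\omega)=\prod_{k=1}^n\det\bigl(L_\omega^k:H^{n-k}\to H^{n+k}\bigr),$$
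computed in fixed bases. It is a \emph{polarization} if moreover
$$i^{p-q}(-1)^{k(k-1)/2}\int u\,\bar u\,\omega^{n-k}>0$$
for every nonzero $u\in H^{p,q}$, $k=p+q\le n$, which is \emph{primitive},
i.e.\ satisfies $\omega^{n-k+1}u=0$.

On $\{D\ne0\}$ the primitive spaces vary continuously and these Hermitian forms
are non-degenerate. So the polarizations form a union of connected components
of $\{D\neq0\}$. We call such a component a \emph{Lefschetz cone} of $H$. It is
stable under positive scalars and under the identity component of the Lie group
$\Aut(H)$. For example, $\cL(X)$ is a Lefschetz cone of $H^*(X,\R)$.

\medskip
{\bf (2.2)} We recall the Hodge metric. Let $Y$ act on $H^k$ by $k-n$, let $J$
act on $H^{p,q}$ by $i^{p-q}$, and put
$$Q(u,v)=(-1)^{k(k-1)/2}\int uv\qquad (u\in H^k).$$
For $\alpha\in V$, the operator $L_\alpha$ is skew for $Q$ and commutes with
$J$.

Let $\omega$ be Lefschetz and put $L=L_\omega$. There is a unique operator
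$\Lambda$ of degree $-2$ with $[L,\Lambda]=Y$, and it depends smoothly on
$\omega$. Let $w=\exp(\frac\pi2(L-\Lambda))$ be the Weyl element of this
$\mathfrak{sl}_2$-triple. For $u$ primitive of degree $n-d$ one has
$w(L^ju/j!)=(-1)^jL^{d-j}u/(d-j)!$. Hence $\omega$ is a polarization if and
only if
$$\langle u,v\rangle_\omega=Q(Ju,w\bar v)$$
is a positive definite Hermitian form. In that case $\|\cdot\|_\omega$ denotes
both the norm on $H_\C$ and the Hilbert-Schmidt norm on $\End(H_\C)$. Note that
$\|1\|_\omega^2=\int\omega^n/n!$.

If $g\in\Aut(H)$ and both $\omega$ and $g\omega$ are polarizations, then $g$ is
a similarity from $\|\cdot\|_\omega$ to $\|\cdot\|_{g\omega}$. It is an
isometry if $g\omega=\omega$.

\medskip
{\bf (2.3)} The following statement contains Theorem \ref{convexint}.

\begin{theorem}\label{convex}
Let $C$ be a Lefschetz cone of a Hodge algebra of dimension $n\ge1$. Then $C$
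is convex, $\log|D|$ is concave on $C$, and $\Cb$ is strictly convex.
\end{theorem}

\begin{remark}
(1) The statement resembles G\aa rding's theorem on hyperbolicity cones [Ga],
but no hyperbolicity of $D$ is used.

(2) It is suggested by the horizontal pseudoconvexity of period domains [GS],
together with the convexity of pseudoconvex tube domains. The proof below is a
direct computation with $\mathfrak{sl}_2$-triples, in the setting of Looijenga
and Lunts [LL].
\end{remark}

\begin{lemma}\label{adjoint}
Let $\omega$ be a polarization, let $\alpha\in V$, and put
$B=\frac12[L_\alpha,\Lambda]$. Then $[B,L]=L_\alpha$, and the adjoint of
$L_\alpha$ is $L_\alpha^*=[\Lambda,B]$. In particular $L^*=\Lambda$ and $w$ is
unitary.
\end{lemma}

\begin{proof}
We have $[L,L_\alpha]=0$ and $[Y,L_\alpha]=2L_\alpha$. Thus
$[B,L]=-\frac12[L_\alpha,Y]=L_\alpha$. The same two relations show that there
is an $\mathfrak{sl}_2$-equivariant linear map
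$\iota:\mathfrak{sl}_2\to\End(H)$ with $\iota(L)=L_\alpha$. Since $L_\alpha$ is
real, skew for $Q$ and commutes with $J$, we have
$L_\alpha^*=-w^{-1}L_\alpha w$. In $\mathfrak{sl}_2$,
$$-w^{-1}Lw=\Lambda=-\tfrac12[\Lambda,[\Lambda,L]].$$
Applying $\iota$ gives
$L_\alpha^*=-\frac12[\Lambda,[\Lambda,L_\alpha]]=[\Lambda,B]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{convex}]
Fix $\alpha\in V$, and let a dot denote the derivative in the direction
$\alpha$ at a point $\omega\in C$. By Lemma \ref{adjoint}, $\dot L=[B,L]$. So
the derivative of $L^k$ is $BL^k-L^kB$, and
$$(\log|D|)^{\displaystyle\cdot}
=\sum_{k=1}^n\bigl(\tr(B|H^{n+k})-\tr(B|H^{n-k})\bigr)=\tr(\sigma B).$$
Here $\sigma$ acts on $H^k$ by the sign $\sigma_k\in\{-1,0,1\}$ of $k-n$.

Differentiating $[L,\Lambda]=Y$ and using $[B,Y]=0$, we get
$[L,\dot\Lambda-[B,\Lambda]]=0$. As ${\rm ad}\,L$ is injective on operators of
degree $-2$, it follows that $\dot\Lambda=[B,\Lambda]=-L_\alpha^*$. Hence
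$\dot B=-\frac12[L_\alpha,L_\alpha^*]$, and the second derivative of $\log|D|$
is
$$\tr(\sigma\dot B)=-\frac12\sum_k(\sigma_{k+2}-\sigma_k)\,
\bigl\|L_\alpha|H^k\bigr\|_\omega^2\ \le\ 0 .$$
Thus $\log|D|$ is concave on every segment contained in $C$.

Fix $x\in C$. The set of $y\in C$ with $[x,y]\subset C$ is open and nonempty.
On each such segment $|D|\ge\min(|D(x)|,|D(y)|)$. This inequality passes to
limits, so the set is also closed in $C$. Since $C$ is connected, it is convex.

Finally, suppose $\pm\alpha\in\Cb$. Then $\omega+t\alpha\in C$ for all
$t\in\R$. A polynomial whose absolute value is positive and log-concave on $\R$
is constant. So $D(\omega+t\alpha)$ is constant, and so is its factor
$\int(\omega+t\alpha)^n$. Thus $\int\alpha\omega^{n-1}=0$ and, if $n\ge2$, also
$\int\alpha^2\omega^{n-2}=0$. As $\omega$ is a polarization, $\alpha=0$.
\end{proof}

\section{Some Hodge-theoretic consequences of convexity}

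In Sections 3--5, $H$ is a Hodge algebra of dimension $n\ge1$ with a Lefschetz
cone $C$, and $\omega\in C$ is fixed.

\medskip
{\bf (3.1)} Put $F^a=\bigoplus_{p\le n-a}H^{p,q}$. For a polarization $\eta$,
the filtration $\exp(iL_\eta)F$ is a Hodge structure of weight $n$ on $H$,
polarized by $Q$ up to sign, and its Hodge norm is the one in (2.2).

Let $\theta\in\Cb$. By Theorem \ref{convex}, $\omega+t\theta$ is a polarization
for all $t\ge0$. Hence $z\mapsto\exp(zL_\theta)\exp(iL_\omega)F$ is a nilpotent
orbit, and the following two known results apply.

\begin{theorem}\label{hodge}
Let $\theta\in\Cb\setminus\{0\}$.
\begin{itemize}
\item[(1)] {\rm (Descent Lemma, [CKS2]; see [Ca, \S3] for this form.)} The
algebra $H_\theta=H/\Ann(\theta)$, with the integral $u\mapsto\int\theta u$, is
a Hodge algebra of dimension $n-1$. The image of every element of $C$ is a
polarization of it.
\item[(2)] {\rm (Norm estimate, [Sc, Theorem 6.6], [CKS1, Theorem 5.21].)} A
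vector $v\in H$ lies in the $j$-th step of the weight filtration of $L_\theta$,
centered at $0$, if and only if $\|v\|^2_{\omega+t\theta}=O(t^j)$ as
$t\to\infty$. In particular, if $\theta^{m+1}=0$ and
$\|v\|^2_{\omega+t\theta}=O(t^{-m})$, then $v\in\theta^mH$.
\end{itemize}
\end{theorem}

We equip $H_\theta$ with the Lefschetz cone containing the image of $C$. The
construction can then be repeated. For a nonzero product $\Omega$ of $j$
elements of $\Cb$, it gives a Hodge algebra $H_\Omega=H/\Ann(\Omega)$ of
dimension $n-j$, polarized by the image of $C$. In particular
$\int\Omega\,\omega^{n-j}>0$.

\begin{lemma}\label{index}
Let $x,\theta\in\Cb\setminus\{0\}$.
\begin{itemize}
\item[(1)] If $n\ge2$, the form $q(u,v)=\int uv\,\omega^{n-2}$ on $V$ has
signature $(1,*)$, and $\Cb$ lies in its closed positive cone. If $x\theta=0$,
then $x$ and $\theta$ are proportional.
\item[(2)] If $\theta^m\neq0$ with $m\ge1$, then $x\theta^{m-1}\ne0$.
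\end{itemize}
\end{lemma}

\begin{proof}
(1) The signature comes from the definition of a polarization. We have just
seen that $q(x,x)\ge0$ and $q(x,\omega)>0$. Two orthogonal vectors in the
closed positive cone are proportional.

(2) Let $j\ge1$ be minimal with $x\theta^j=0$, and suppose $j\le m-1$. In
$H_{\theta^{j-1}}$ the images of $x$ and $\theta$ are nonzero and have product
zero. By (1) they are proportional. So $\theta^{j+1}=0$, a contradiction.
\end{proof}

{\bf (3.2)} The space $V$ is usually not defined over $\Q$, so we shall have to
control all of $H^2$ by means of $C$. The next lemma does this.

\begin{lemma}\label{monotone}
For $\alpha\in H^2_\C$ and $\eta,\xi\in C$ we have
$\|L_\alpha\|_{\eta+\xi}\le\|L_\alpha\|_\eta$.
\end{lemma}

\begin{proof}
The graded tensor product $H\otimes H$ is a Hodge algebra of dimension $2n$.
Put $\hat\eta=\eta\otimes1+1\otimes\eta$. The objects $Q$, $J$, $w$ attached to
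$(H\otimes H,\hat\eta)$ are the tensor squares of those attached to $(H,\eta)$.
So $\hat\eta$ is a polarization, and its metric is the tensor product metric.
All the $\hat\eta$ with $\eta\in C$ lie in one Lefschetz cone.

Identify $u\otimes u'$ with the operator $x\mapsto Q(u',x)u$. For every $\eta$
this is an isometry onto $\End(H_\C)$, because $J$ and $w$ are unitary. It
turns multiplication by $\hat\xi$ into ${\rm ad}\,L_\xi$. Hence $L_\alpha$
corresponds to a class $v$ of degree $2n+2$ with $\hat\eta v=\hat\xi v=0$. By
orthogonality we may assume that $\alpha$, and so $v$, has pure Hodge type.

Write $v=\hat\eta^2u$ with $u$ of degree $2n-2$. Then $u$ is primitive, and
$$\|L_\alpha\|_\eta^2=2\epsilon\int v\bar u,$$
where $\epsilon$ is the sign in (2.1) for the type of $u$. Differentiate with
respect to $\eta$ in the direction $\xi$. As $v$ is constant,
$\hat\eta^2\dot u=-2\hat\xi\hat\eta u$. So the derivative of
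$\|L_\alpha\|^2_\eta$ is
$$-4\epsilon\int\hat\xi\,\hat\eta\,u\bar u .$$
Since $\hat\xi\hat\eta^2u=0$, the image of $u$ in $(H\otimes H)_{\hat\xi}$ is
primitive. By Theorem \ref{hodge}(1) the derivative is at most $0$. This holds
at every point of the segment $[\eta,\eta+\xi]\subset C$.
\end{proof}

\section{Real rank and dynamical degrees}

{\bf (4.1)} We call $a\in\Aut(H)$ \emph{hyperbolic} if it is diagonalizable
with positive eigenvalues. Then $a^t\in\Aut(H)$ for all real $t$, so $a$
preserves $C$. In this section $T$ denotes the identity component of the group
of real points of a split torus in $\Aut(H)$. Its elements are hyperbolic.

A \emph{flag} is a sequence $\theta_1,\dots,\theta_m\in V$ such that each
$\theta_j$ maps to a nonzero element of the closed Lefschetz cone of
$$H_{j-1}:=H/\Ann(\theta_1\cdots\theta_{j-1}),\qquad H_0=H .$$
This makes sense inductively by Theorem \ref{hodge}(1). The flag is
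\emph{$T$-stable} if each line $\R\,\theta_1\cdots\theta_j$ is. In that case
$T$ acts on each $H_j$, and it acts on the image of $\theta_j$ in $H_{j-1}$ by
a character $\chi_j:T\to\R_{>0}$.

Flags play the role of the quasi-nef sequences of [Zh]. Once Theorem
\ref{convex} is available, the argument of [DS] and [Zh] takes the following
short form.

\begin{lemma}\label{kernel}
Let $\theta_1,\dots,\theta_m$ be a $T$-stable flag. If $a\in T$ acts trivially
on $H_m$ and $\chi_1(a)=\dots=\chi_m(a)=1$, then $a=1$.
\end{lemma}

\begin{proof}
By descending induction along the flag we may assume $m=1$. We claim that $a$
is trivial on $V$. This is clear if $n=1$, since then $V=\R\theta_1$.

Let $n\ge2$ and suppose $a|V\neq1$. Replacing $a$ by $a^{-1}$ if necessary, we
may assume that its spectral radius $\rho$ on $V$ exceeds $1$. By
Birkhoff-Perron-Frobenius' Theorem [Bir], there is $x\in\Cb\setminus\{0\}$ with
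$ax=\rho x$. The image of $x$ in $H_1$ must vanish, that is, $x\theta_1=0$. By
Lemma \ref{index}(1), $x$ is proportional to $\theta_1$. This gives $\rho=1$, a
contradiction.

So $a$ fixes $\omega$ and is an isometry of $\|\cdot\|_\omega$. Being
hyperbolic, it is trivial.
\end{proof}

\begin{theorem}\label{rank}
We have $\dim T\le n$. If $T$ acts trivially on $H^{2n}$, then
$\dim T\le n-1$.
\end{theorem}

\begin{proof}
Apply Theorems \ref{convex} and \ref{LK} successively to $H_0,\dots,H_{n-1}$.
We obtain a $T$-stable flag of length $n$. Since $H_n=\R$, Lemma \ref{kernel}
shows that $(\chi_1,\dots,\chi_n)$ is injective. The product $\chi_1\cdots\chi_n$
is the character of $T$ on $H^{2n}$.
\end{proof}

{\bf (4.2)} Let $g\in\Aut(H)$ preserve $C$. Let $V^p$ be the span of the
products of $p$ elements of $V$, and let $d_p(g)$ be the spectral radius of $g$
on $V^p$ modulo the kernel of its pairing with $V^{n-p}$. For
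$x_1,\dots,x_n\in C$, the matrix coefficient
$\int g^t(x_1\cdots x_p)\,x_{p+1}\cdots x_n$ is non-negative, and it is at most
a constant times
$$D_p(t)=\int(g^t\omega)^p\omega^{n-p}.$$
Therefore $d_p(g)=\lim_{t\to\infty}D_p(t)^{1/t}$. By hard Lefschetz, $d_1(g)$
is the spectral radius of $g$ on $V$ itself.

\begin{proof}[Proof of Theorem \ref{endo}(1)]
The map $f^*$ is injective, so it lies in $\cA(X)$. It sends a K\"ahler class
to a nef Lefschetz class, so it preserves $C=\cL(X)$. Thus $d_p(f^*)$ is the
usual dynamical degree $d_p$. Let $a\in\cA(X)$ act by $|\lambda|$ on the
generalized $\lambda$-eigenspace of $f^*$, for each $\lambda$. Then $a$ is
hyperbolic and $d_p(a)=d_p$.

Choose $\theta\in\Cb\setminus\{0\}$ with $a\theta=d_1\theta$, and let $d'_p$ be
the degrees of $a$ on $H_\theta$. They are the growth rates of
$E_p(t)=\int\theta\,(a^t\omega)^p\omega^{n-1-p}$. Vectors $x,y,z$ in the closed
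positive cone of a form $q$ of signature $(1,*)$ satisfy
$$q(x,x)\,q(y,z)\le 2\,q(x,y)\,q(x,z).$$
For $1\le p\le n-1$, apply this to $(x,y,z)=(a^t\omega,\omega,\theta)$ in
$H_\Omega$, where $\Omega=(a^t\omega)^{p-1}\omega^{n-p-1}$. With $g=a$ in the
definition of $D_p$, we get $D_{p+1}E_{p-1}\le2D_pE_p$. Hence
$$d_{p+1}/d_p\le d'_p/d'_{p-1}.$$
Comparing the actions on $H^{2n}$ and on the top degree of $H_\theta$ gives
$d_n=d_1d'_{n-1}$. So all these inequalities are equalities.

By induction there is a flag of length $n$ such that $\theta_1\cdots\theta_p$
is an eigenvector of $a$ with eigenvalue $d_p$, for every $p$. This flag is
stable under the Zariski closure of $\{a^t\}$, which is a split torus. By Lemma
\ref{kernel}, the characters $\chi_p$ span the character group of this torus
over $\Q$. Now $\chi_p(a)=d_p/d_{p-1}$, and each $|\lambda|$ is the value of a
character at $a$.
\end{proof}

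\section{Unipotent groups}

{\bf (5.1)} Let $U\subset\Aut(H)$ be a unipotent algebraic subgroup. Its Lie
algebra $\fu$ acts on $H$ by nilpotent derivations, and it kills $H^{2n}$. Let
$\fu^jH^2$ be the span of the classes $y_1\cdots y_j\alpha$ with $y_i\in\fu$
and $\alpha\in H^2$. Put
$$\ell(U)=\max\{j\ge0\mid \fu^jH^2\ne0\}.$$

\begin{lemma}\label{class}
If $U$ has nilpotency class $c$, then $2c\le\ell(U)$. If $n=1$, then $U$ is
trivial.
\end{lemma}

\begin{proof}
Let $0\neq y\in\fu$. Then $y\omega\ne0$, because a unipotent isometry is
trivial. The function $\int(\exp(ty)\omega)^n$ is constant. Its first
derivative gives $\int(y\omega)\,\omega^{n-1}=0$. So $n\ge2$ and $y\omega$ is
primitive. Its second derivative gives
$$\int(y^2\omega)\,\omega^{n-1}=-(n-1)\int(y\omega)^2\omega^{n-2}>0 .$$
Thus $y^2\omega\neq0$. If $c\ge1$, take $y$ in the last nonzero term of the
lower central series. Then $y^2\omega\in\fu^{2c}H^2$.
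\end{proof}

{\bf (5.2)} The next proposition is the inductive step. One may think of
$\theta^m$ as the class of a fibre of an invariant fibration over an
$m$-dimensional base. The point of (1) is that the line $\R\theta^m$ is
determined by the action of $U$ on the ring $H$ alone. It is therefore rational
whenever $U$ is.

\begin{proposition}\label{step}
Assume $U\neq\{1\}$, and put $\ell=\ell(U)$ and $W=\fu^\ell H^2$. There are
$\theta\in W\cap\Cb$ and an integer $m$ with $1\le m\le n-1$ such that:
\begin{itemize}
\item[(1)] $\theta^m\neq0$, and the span $W^m$ of the products of $m$ elements
of $W$ is the line $\R\theta^m$;
\item[(2)] the image $U'$ of $U$ in $\Aut(H_{\theta^m})$ satisfies
$\ell\le\ell(U')+2$.
\end{itemize}
\end{proposition}

\begin{proof}
By Lemma \ref{class}, $\ell\ge2$. For a sequence
$\mathbf y=(y_1,\dots,y_\ell)$ in $\fu$, put
$$g_{\mathbf y}(t)=\exp(ty_1)\cdots\exp(ty_\ell),\qquad
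\Phi_{\mathbf y}=\lim_{t\to\infty}t^{-\ell}g_{\mathbf y}(t)|H^2 .$$
The limit exists and has image in $W$, and $\Phi_{\mathbf y}\omega\in\Cb$. The
part of $\Phi_{\mathbf y}$ which is linear in each $y_i$ is
$y_1\cdots y_\ell$. So the images of the $\Phi_{\mathbf y}$ span $W$. Choose a
finite set $\Sigma$ of sequences for which these images already span $W$, and
put
$$\theta=\sum_{\mathbf y\in\Sigma}\Phi_{\mathbf y}\omega\ \in\ W\cap\Cb .$$
Note that $\fu\theta=0$.

\medskip
\emph{Proof of} (1). The map $h_t=t^{-\ell}g_{\mathbf y}(t)|H^2$ is the
restriction of an automorphism of $H$ preserving $C$, namely the one acting on
$H^k$ by $t^{-k\ell/2}g_{\mathbf y}(t)$. Hence, for $\alpha\in H^2$,
$$\|L_{h_t\alpha}\|_{h_t\omega}=\|L_\alpha\|_\omega .$$
Let $\mathbf y\in\Sigma$ and $\varepsilon>0$. For large $t$ we have
$\theta+\varepsilon\omega-h_t\omega\in C$. Applying Lemma \ref{monotone} and
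letting $t\to\infty$, we obtain
$$\|L_{\Phi_{\mathbf y}\alpha}\|_{\theta+\varepsilon\omega}\le\|L_\alpha\|_\omega .$$
Since $\|L_\beta\|_{t\eta}=t^{-1}\|L_\beta\|_\eta$ for $\beta\in H^2$, it
follows that
$$\|L_\beta\|_{\omega+t\theta}=O(t^{-1})\qquad\text{for every }\beta\in W .$$
In particular $\theta\neq0$. Let $m\ge1$ be maximal with $\theta^m\ne0$. Then
$\|1\|^2_{\omega+t\theta}=O(t^m)$. So for $\beta_1,\dots,\beta_m\in W$,
$$\|\beta_1\cdots\beta_m\|^2_{\omega+t\theta}=O(t^{-2m}t^m)=O(t^{-m}).$$
By Theorem \ref{hodge}(2), $\beta_1\cdots\beta_m$ lies in
$\theta^mH\cap H^{2m}=\R\theta^m$.

\medskip
\emph{Proof that $m<n$.} Define a linear form on $V$ by
$$\varphi(x)=\int x\,\theta^{m-1}\omega^{n-m}.$$
It is positive on $C$, and $\varphi(\theta)>0$. Fix $\mathbf y\in\Sigma$ with
$\varphi(\Phi_{\mathbf y}\omega)>0$. Then $\varphi(g_{\mathbf y}(t)\omega)$ is
a polynomial of degree exactly $\ell$. If $m=n$, the form $\varphi$ would be
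$U$-invariant and this polynomial would be constant. Hence $m<n$.

\medskip
\emph{Proof of} (2). For $x,z\in V$, put
$$q(x,z)=\int xz\,\theta^{m-1}\omega^{n-m-1},\qquad \psi(x)=q(x,\theta).$$
Thus $\varphi(x)=q(x,\omega)$.

\medskip
{\bf Claim.} For each $y\in\fu$ there is a constant $K$ such that
$|\varphi(yx)|\le K\sqrt{\varphi(x)\psi(x)}$ for all $x\in C$.

\medskip
Indeed, $y$ is a derivation which kills $\theta$ and $H^{2n}$. Therefore
$$\varphi(yx)=-(n-m)\,q(x,y\omega)\qquad(x\in V).$$
Taking $x=\theta$ gives $q(\theta,y\omega)=0$.

We now work in $H_{\theta^{m-1}}$. By Lemma \ref{index}(1), $q$ has signature
$(1,*)$ there, and $\theta$ is a nonzero isotropic vector. Let $\theta'$ be the
isotropic vector in the plane spanned by $\theta$ and $\omega$ with
$q(\theta,\theta')=1$. Decompose $x\in C$ as $x_1\theta+x_2\theta'+x_\perp$,
with $x_\perp$ in the negative definite orthogonal complement of this plane.
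Then
$$x_1,x_2\ge0,\qquad -q(x_\perp,x_\perp)\le2x_1x_2,\qquad \psi(x)=x_2,$$
and $\varphi(x)$ is a combination of $x_1$ and $x_2$ with fixed positive
coefficients. The vector $y\omega$ has no $\theta'$-component. So
$|q(x,y\omega)|$ is at most a constant times $x_2+\sqrt{x_1x_2}$. This proves
the claim.

\medskip
Join $\omega$ to $g_{\mathbf y}(t)\omega$ inside $C$ by the $\ell$ arcs
$$x(\tau)=\exp(\tau y_j)\exp(ty_{j+1})\cdots\exp(ty_\ell)\,\omega,
\qquad 0\le\tau\le t,\quad j=\ell,\dots,1 .$$
The form $\psi$ factors through the degree two part of $H_{\theta^m}$. Hence
$\psi=O(t^{\ell(U')})$ uniformly on these arcs. By the claim,
$$\Bigl|\frac{d}{d\tau}\sqrt{\varphi(x(\tau))}\Bigr|=O(t^{\ell(U')/2}).$$
Integrating, we find $\varphi(g_{\mathbf y}(t)\omega)=O(t^{\ell(U')+2})$. As
this polynomial has degree $\ell$, (2) follows.
\end{proof}

\begin{corollary}\label{unip}
Every unipotent algebraic subgroup $U$ of $\Aut(H)$ satisfies
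$\ell(U)\le2n-2$, and has nilpotency class at most $n-1$.
\end{corollary}

\begin{proof}
Use Proposition \ref{step}, Lemma \ref{class} and induction on $n$.
\end{proof}

Theorem \ref{endo}(2) is the case of the one-parameter group through the
unipotent part of $f^*$. For an automorphism of null entropy, that bound is due
to [DLOZ].

\section{Theorem of Tits type for the cohomology ring}

{\bf (6.1)} We use standard facts on algebraic groups, for which see [Bo]. The
following statement is slightly stronger than what we need.

\begin{theorem}\label{abstract}
Let $H$ be a Hodge algebra of dimension $n\ge1$ with a Lefschetz cone $C$, and
let $H_\Q$ be a $\Q$-form of the graded algebra $H$. Let $\G\subset\GL(H_\Q)$
be a connected algebraic group over $\Q$ with $\G(\R)\subset\Aut(H)$, having no
nontrivial character over $\Q$. Let $U$ be a normal unipotent $\Q$-subgroup.
Then
$$2\rank_\R\G+\ell(U)\le 2n-2 .$$
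\end{theorem}

\begin{proof}
We argue by induction on $n$. Let $T$ be the identity component of the group of
real points of a maximal $\R$-split torus of $\G$. The group $\G$ acts
trivially on the rational line $H^{2n}$. So if $U$ is trivial, in particular if
$n=1$, the result is Theorem \ref{rank}.

Suppose $U\ne\{1\}$, and take $W$, $\theta$, $m$ as in Proposition \ref{step}.
The space $W$ is $\G$-stable and defined over $\Q$. Hence so is the line
$W^m=\R\theta^m$, and $\G$ acts trivially on this line. The algebra
$H'=H_{\theta^m}=H/\Ann(W^m)$ has dimension $n-m\ge1$ and inherits a $\Q$-form.
The images $\G'$ and $U'$ of $\G$ and $U$ in $\GL(H'_\Q)$ satisfy the
hypotheses of the theorem.

We construct a $T$-stable flag $\theta_1,\dots,\theta_m$ in $W\cap V$ such that
$\theta^{m-j}\neq0$ in $H_j$ for each $j$. Suppose that
$\theta_1,\dots,\theta_j$ have been found and $j<m$. Intersect the image of
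$W\cap V$ in $H_j$ with the closed Lefschetz cone of $H_j$. We get a $T$-stable
strictly convex closed cone. It is nonzero, because it contains the image of
$\theta$. By Theorem \ref{LK} it contains a common eigenvector of $T$, which we
lift to $\theta_{j+1}\in W\cap V$. Lemma \ref{index}(2), applied in $H_j$,
gives $\theta^{m-j-1}\ne0$ in $H_{j+1}$.

The nonzero product $\theta_1\cdots\theta_m$ spans $W^m$. Hence $H_m=H'$ and
$\chi_1\cdots\chi_m=1$. By Lemma \ref{kernel}, the kernel of the action of $T$
on $H'$ has dimension at most $m-1$. So $\rank_\R\G\le m-1+\rank_\R\G'$.
Proposition \ref{step}(2) and the induction hypothesis now give
\begin{align*}
2\rank_\R\G+\ell(U)&\le 2(m-1)+2\rank_\R\G'+\ell(U')+2\\
&\le 2m+2(n-m)-2=2n-2 .\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Theorem \ref{rank} gives $r\le n$. Let $\G^1$ be the identity component of the
common kernel of the characters of $\G$ defined over $\Q$. It has no nontrivial
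character over $\Q$, and it contains the unipotent radical $U$. The quotient
$\G/\G^1$ is a split torus of dimension $s$, so $\G^1$ has real rank
$r-s\ge0$. By Lemma \ref{class} and Theorem \ref{abstract},
$$2(r-s)+2c\le2(r-s)+\ell(U)\le2n-2 .$$

Conversely, let $(r,s,c)$ satisfy the inequalities, and put $k=n-r+s$. Then
$k\ge s$ and $k\ge c+1$. Let $\mathcal O$ be the ring of integers of a totally
real field of degree $r-s+1$, and split $\Z^n$ into $k$ blocks:
$$\Z^n=\mathcal O\oplus\Z\oplus\dots\oplus\Z .$$
Consider the semigroup generated by the following integer matrices:
\begin{itemize}
\item the units of $\mathcal O$, acting on the first block;
\item for each $j\le s$, multiplication by $2$ on the $j$-th block;
\item the block upper unitriangular matrices whose off-diagonal entries involve
only the first $c+1$ blocks.
\end{itemize}
By Dirichlet's unit theorem, the identity component of its Zariski closure is
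the semidirect product of a unipotent group of class $c$ and a torus. This
torus is isogenous to the product of the norm one torus of the field and a
$\Q$-split torus of dimension $s$. So the invariants are $(r,s,c)$.

The semigroup acts by surjective endomorphisms on $E^n$, for any elliptic curve
$E$, and the representation of $\GL_n$ on $H^*(E^n,\Q)$ is faithful. If $s=0$,
the semigroup is a solvable group of automorphisms. (For $r=n-1$ and $s=c=0$
this is the example of [DS].)
\end{proof}

{\bf (6.2)} It remains to return to groups of automorphisms.

\begin{proof}[Proof of Corollary \ref{tits}]
The identity component $\G$ of the Zariski closure of $G^*$ is defined over
$\Q$, and $\G(\R)\subset\cA(X)$. The Zariski dense subgroup $G^*\cap\G$
preserves the lattice $H^*(X,\Z)/{\rm torsion}$. On this subgroup, the values
of a character defined over $\Q$ form a subgroup of $\Q^\times$ with bounded
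denominators, so they are $\pm1$. Hence $s=0$, and Theorem \ref{main} gives
$r+c\le n-1$.

Suppose that $G$ does not contain $\Z*\Z$. Then neither does $G^*$, so $\G$ is
solvable by Tits' Theorem. Let $G_1$ consist of the $g\in G$ such that $g^*$
lies in $\G$ and acts trivially on the lattice modulo $3$. It has finite index
in $G$.

Triangularize $\G$ over $\C$ and take the logarithms of the absolute values of
the diagonal entries. This defines a homomorphism from $G_1$ to a real vector
space, with image in a subspace of dimension $r$. Its kernel is $N(G_1)$ and
its image is discrete, as in [KOZ, Lemma 2.4]. So $G_1/N(G_1)$ is free abelian
of rank at most $r$.

By Kronecker's theorem, the eigenvalues of an element of $N(G_1)^*$ are roots
of unity. The congruence condition forces them to be $1$. So $N(G_1)^*$ lies in
the unipotent radical of $\G$ and has class at most $c$. This proves (2).

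In the examples above with $s=0$, the rank of $G_1/N(G_1)$ is $r$ and the class
of $N(G_1)^*$ is $c$. So all pairs occur.
\end{proof}

\begin{remark}
(1) The proof of $r+c\le n-1$ applies to any subgroup of $\cA(X)$ preserving
the integral lattice, whether or not it is induced by maps of $X$.

(2) Let $X$ be a normal complex projective variety with arbitrary
singularities. A group $G\subset\Aut(X)$ lifts to an equivariant resolution
$\tilde X$. Its Zariski closure on ${\rm NS}(X)_\Q$ is a quotient of its
Zariski closure on $H^*(\tilde X,\Q)$. Neither $r$ nor $c$ increases in a
quotient, so $r+c\le n-1$ also holds for the action on ${\rm NS}(X)$.
\end{remark}

\end{document}
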